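\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Instability of hyperbolic 3-manifold groups]{Hyperbolic 3-manifold groups need not be Hilbert--Schmidt stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is matricially stable if unitary matrices which nearly satisfy its relations, in the normalized Hilbert--Schmidt norm, can be slightly moved so as to satisfy them exactly. Our main result is that there are closed hyperbolic 3-manifolds whose fundamental groups are not matricially stable, even if a small increase of the dimension is allowed. The same holds for some hyperbolic limit groups. The proof compares the metric entropy of a family of approximate representations with the dimension of the variety of exact ones.
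\end{abstract}

\maketitle

\section*{Introduction}

Whether an approximate solution of a system of matrix equations has to lie near an exact one depends both on the equations and on the norm. Almost commuting unitaries need not be near commuting ones in the operator norm (\cite{V1}), but they always are in the normalized Hilbert--Schmidt norm (\cite{Gl}). Hadwin and Shulman \cite{HS} studied this question, for the latter norm, when the equations are the relations of a group. If the answer is positive, with estimates independent of the size of the matrices, the group is called {\it matricially stable}, or Hilbert--Schmidt stable. If one is also allowed to enlarge the matrices by a small fraction of their size, one gets the weaker notion of {\it flexible stability} (\cite{BL}; see Section 1).

The known stable non-amenable groups mostly come from low-dimensional topology and combinatorial group theory. They include many one-relator groups with center, in particular the groups of torus knots (\cite{HS}), virtually free groups (\cite{GS}) and right-angled Artin groups on chordal graphs (\cite{Sp}). Fournier-Facio and Willett \cite{FW} proved that all finitely generated 3-manifold groups and all limit groups are {\it very flexibly} stable: their approximate representations are close to corners of finite-dimensional representations, with no bound on the dimension. It is natural to ask whether the extra dimensions can be removed. The standard sources of instability for residually finite non-amenable groups are property (T) (\cite{BL}), relative property (T) (\cite{ISW}) and products of free groups (\cite{Io}). None of them is available here, since these groups have the Haagerup property and do not contain $F_2\times F_2$.

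In this paper we show that the answer is negative for both classes. The main result is that {\it there are closed hyperbolic 3-manifolds whose fundamental groups are not flexibly stable, and hence not matricially stable} (Theorem \ref{main}). We also prove that {\it there is a hyperbolic limit group which is not flexibly stable} (Theorem \ref{limit}). It is a double of a free group along finitely many cyclic subgroups. As far as we know, no unstable group was known in either class.

Our groups map onto a free product $Q\ast F_h$, where $Q$ is a fixed unstable group and $h$ is large. By itself this proves nothing, since so do free groups. However, it produces approximate representations depending on $h$ arbitrary unitaries. We arrange that exact representations can have so many parameters only if they send the relators of $Q$ to scalars up to small {\it rank} (Theorem \ref{criterion}). What we need from $Q$ is therefore that its approximate representations cannot be corrected even up to small rank. This auxiliary fact is Theorem \ref{rank}.

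Several ingredients adapt known ideas. Almost trivial central characters of Kazhdan groups were used to produce approximate representations in \cite{Thom} and \cite{ISW}. The proof of Theorem \ref{rank} uses Garland's method \cite{Ga}, in the nonlinear spirit of \cite{Wa} and \cite{IN}, for the log-determinant divergence (see \cite{Sra}). The counting in Section 3 is modelled on free entropy dimension \cite{V2} and on \cite{BPR}. Lemma \ref{equation} is a complex version of the trajectory argument used for word maps on finite classical groups (see \cite{EbJ}).

\section{Preliminaries}

For $x\in M_n(\mathbb C)$ we denote by $\tr x$ the normalized trace and put $\|x\|_2=(\tr x^*x)^{1/2}$,
\[
\rk x=\frac{\operatorname{rank}x}{n},\qquad \prk x=\min_{\zeta\in\mathbb C}\rk(x-\zeta).
\]
Note that $\|x\|_2^2\le\|x\|^2\rk x$. On the unitary group $U(n)$ the function $\prk$ is invariant under conjugation and inversion, and $\prk(uv)\le\prk u+\prk v$.

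Unless stated otherwise, $\dim$ is the real dimension of a semialgebraic set. If the non-empty fibers of a semialgebraic map have dimension at most $d$ (exactly $d$), then the dimension of the domain is at most (exactly) $d$ plus that of the image. The largest eigenspace of $u\in U(n)$ has complex dimension $(1-\prk u)n$. Hence
\begin{align}
\dim\{x\in U(n)\mid xu=ux\}&\le(1-\prk u)n^2,\label{cent}\\
\dim\{u\in U(n)\mid\prk u\le\eta\}&\le2\eta n^2+1.\label{small}
\end{align}

Let $G=\langle S\mid\mathcal R\rangle$ be a finite presentation. A map $\varphi:S\to U(n)$ is a {\it $\delta$-almost homomorphism} if $\|r(\varphi)-1\|_2\le\delta$ for all $r\in\mathcal R$.

\begin{definition}
$G$ is flexibly stable if for every $\epsilon>0$ there is $\delta>0$ such that for every $n$ and every $\delta$-almost homomorphism $\varphi:S\to U(n)$ there is a homomorphism $\pi:G\to U(n')$ with $n\le n'\le(1+\epsilon)n$ and $\|\pi(s)-\varphi(s)\oplus1\|_2\le\epsilon$ for all $s\in S$.
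\end{definition}

Requiring $n'=n$ gives matricial stability. Neither property depends on the presentation.

\section{Relations which cannot be corrected up to small rank}

\subsection{Positive matrices.}
For positive definite matrices $A,B,C$ put
\begin{gather*}
f(A,B)=A^{1/2}(A+B)^{-1}A^{1/2}-\tfrac12,\\
d(A,B)=\|f(A,B)\|_2,\qquad\beta(A;B,C)=\tr f(A,B)f(A,C).
\end{gather*}
The matrix $f(A,B)$ is self-adjoint and has norm at most $1/2$. Therefore
\begin{equation}\label{robust}
\|f(A,B)-f(A,B')\|_2^2\le\rk(B-B').
\end{equation}
If $g$ is invertible, then $(gAg^*)^{1/2}=gA^{1/2}u$ for a unitary $u$, and $f(gAg^*,gBg^*)=u^*f(A,B)u$. So $d$ and $\beta$ are invariant under simultaneous congruence. If $A+B=1$, then $f(A,B)=\frac12(A-B)=-f(B,A)$. Hence in general
\begin{equation}\label{Delta}
d(A,B)=d(B,A)=\tfrac12\|\Delta\|_2,\qquad\Delta=(A+B)^{-1/2}(A-B)(A+B)^{-1/2}.
\end{equation}

\begin{lemma}\label{triangle}
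We have $d(A,C)\le6\,(d(A,B)+d(B,C))$ and
\[
\beta(A;B,C)+\beta(B;C,A)+\beta(C;A,B)\ge\frac{d(A,B)^2+d(B,C)^2+d(C,A)^2}{100}.
\]
\end{lemma}

\begin{proof}
We may assume $A+B+C=1$. Below, sums are taken over cyclic permutations of $A,B,C$. Put
\[
V=\sum\|A-\tfrac13\|_2^2=\tfrac13\sum\|A-B\|_2^2 .
\]
Then $\sum\tr(A+B)(A+C)=\frac43-\frac V2$. Expanding
\[
\big\|(A+B)^{-1/2}A(A+C)^{-1/2}-\tfrac34(A+B)^{1/2}(A+C)^{1/2}\big\|_2^2\ge0
\]
we get
\[
\tr A(A+B)^{-1}A(A+C)^{-1}\ge\tfrac32\tr A-\tfrac9{16}\tr(A+B)(A+C).
\]
Since $\tr A(A+B)^{-1}+\tr B(A+B)^{-1}=1$, it follows that
\[
\sum\beta(A;B,C)=\sum\tr A(A+B)^{-1}A(A+C)^{-1}-\tfrac34\ge\tfrac9{32}V.
\]
Let $D=(1-C)^{1/2}$ and $a=\sqrt{2/3}$. Then $A-B=D\Delta D$, so
\[
a^2\Delta=(A-B)+(a-D)\Delta D+a\Delta(a-D).
\]
Here $\|\Delta\|,\|D\|\le1$, $\|A-B\|_2\le\sqrt{2V}$ and $\|a-D\|_2\le a^{-1}\|C-\frac13\|_2\le a^{-1}\sqrt V$. This gives $d(A,B)\le3\sqrt V$, and likewise for the other two pairs. The second inequality follows. The first one holds because $\sqrt V\le\|A-B\|_2+\|B-C\|_2\le2d(A,B)+2d(B,C)$.
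\end{proof}

\begin{lemma}\label{lip}
There is an absolute constant $c$ such that
\begin{enumerate}
\item $\|f(A,a)-f(B,a)\|_2\le c\,d(A,B)$ for every scalar $a>0$;
\item $\beta(A;B,C)+\beta(B;A,C)\le c\,d(A,B)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Sigma=A+B$. Let $\Delta'$ be obtained from $\Delta$ by replacing the eigenvalues of modulus greater than $1/2$ with $0$, and let $A',B'=\frac12\Sigma^{1/2}(1\pm\Delta')\Sigma^{1/2}$. Then $A',B'\ge\Sigma/4$ and $\rk(A-A')=\rk(B-B')\le4\|\Delta\|_2^2$.

(1) Since $f(A,a)=\frac12-a(A+a)^{-1}$, we have $\|f(A,a)-f(A',a)\|_2\le2\|\Delta\|_2$, and the same for $B$. Further,
\[
f(A',a)-f(B',a)=a(B'+a)^{-1}\Sigma^{1/2}\Delta'\Sigma^{1/2}(A'+a)^{-1}.
\]
This has 2-norm at most $\|\Delta\|_2$, because
\[
\|a^{1/2}\Sigma^{1/2}(A'+a)^{-1}\|\le2\|(aA')^{1/2}(A'+a)^{-1}\|\le1
\]
and the same holds for $B'$.

(2) We may assume $\Sigma=1$. The left-hand side equals $\frac12\tr\Delta(f(A,C)-f(B,C))$. Now $A,B,A',B'$ commute, so $\rk(A^{1/2}-A'^{1/2})=\rk(A-A')$. Hence $\|f(A,C)-f(A',C)\|_2^2\le12\|\Delta\|_2^2$, and the same for $B$. Finally, $(A'+C)^{-1}$ and $(B'+C)^{-1}$ have norm at most $4$ and differ in 2-norm by at most $16\|\Delta\|_2$, while $\|A'^{1/2}-B'^{1/2}\|_2\le\|\Delta\|_2$. Thus $\|f(A',C)-f(B',C)\|_2\le24\|\Delta\|_2$.
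\end{proof}

\subsection{The group $Q$.}
Fix a prime $p>10^5$. Let $\mathcal O$ be the group algebra over $\mathbb F_p$ of the free group on $u,v$, and let $\Lambda=EL_3(\mathcal O)$ be the group generated by the elementary matrices $e_{ij}(a)$, $a\in\mathcal O$. By \cite{EJ}, $EL_3$ of any finitely generated unital ring has property (T).

Let $L\subset\mathcal O$ be the span of $1,u^{\pm1},v^{\pm1}$. The subgroups $P_1=e_{12}(L)$ and $P_2=e_{23}(L)$ generate a finite $p$-group $P$ of nilpotency class two. Let $\sigma\in\Lambda$ be the cyclic permutation matrix with
\begin{equation}\label{rel}
\sigma^3=1,\qquad\sigma e_{12}(a)\sigma^{-1}=e_{23}(a)\quad(a\in L).
\end{equation}
Taking commutators, one sees that $S=P\cup\{\sigma\}$ generates $\Lambda$. Let $K$ be the group with generators $S$ whose relations are the multiplication table of $P$ and (\ref{rel}). By Whitehead's lemma the matrix $uvu^{-1}v^{-1}\cdot I_3$ belongs to $\Lambda$. Fix a word $z$ in $S$ representing it. Let $\mathcal R$ consist of the relators of $K$ and of $z$, and put
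\[
Q=\langle S\mid\mathcal R\rangle .
\]
This meaning of $Q$, $S$ and $\mathcal R$ is kept for the rest of the paper.

Let $m>p$ be a prime. Send $u,v$ to the $m\times m$ clock and shift matrices over $\overline{\mathbb F}_p$, whose commutator is a scalar of order $m$. We get a finite quotient of $\Lambda$ in which $z$ is central of order $m$. It has an irreducible unitary representation in which $z$ acts as $e^{2\pi i/m}$. Let $E_m:\Lambda\to U(n_m)$ be the direct sum of this representation and its complex conjugate. Since $\Lambda$ is generated by elements of order $p$, taking determinants shows that $m$ divides $n_m$. In particular $n_m\to\infty$. The restriction of $E_m$ to $S$ is a $2\pi/m$-almost homomorphism of $Q$.

The commutant of $E_m$ is $\mathbb C\oplus\mathbb C$. Let $x\mapsto x^0$ be the orthogonal projection onto it. By property (T) there is a constant $c$, independent of $m$, such that
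\begin{equation}\label{gap}
\|x-x^0\|_2\le c\max_{s\in S}\|E_m(s)xE_m(s)^*-x\|_2 .
\end{equation}

Now consider any sequence of maps $\rho=\rho_m:K\to U(N_m)$ such that
\begin{equation}\label{rankhom}
\rk(\rho(g)\rho(h)-\rho(gh))\to0\qquad(g,h\in K).
\end{equation}
For positive definite $H$ write $gH=\rho(g)H\rho(g)^*$. Let $\mathbb E$ denote the average over $s=k\sigma k'$, where $k,k'\in P$ are independent and uniform, and put
\[
\mathcal N(H)=\mathbb E\,d(H,sH)^2,\qquad
\Phi(H)=\tfrac12\,\mathbb E\big(f(H,sH)+f(H,\rho(s)^*H\rho(s))\big).
\]

\begin{lemma}\label{garland}
$\mathcal N(H)\le200\|\Phi(H)\|_2^2+o(1)$, uniformly in $H$.
\end{lemma}

\begin{proof}
In a unitary representation of $P$, let $\Pi_1,\Pi_2,\Pi$ be the projections onto the vectors fixed by $P_1,P_2,P$. We first recall from \cite{EJ} why
\begin{equation}\label{angle}
\|\Pi_1\Pi_2-\Pi\|\le p^{-1/2}.
\end{equation}
It suffices to consider an irreducible representation. If it is one-dimensional, then $\Pi_1\Pi_2=\Pi$. Otherwise $\Pi=0$, and the elements of $P_2$ which commute with $P_1$ in this representation form a subgroup of index at least $p$. Commutators act as scalars, so $\Pi_1y\Pi_1=0$ for $y\in P_2$ outside this subgroup. Thus $\|\Pi_1\Pi_2\Pi_1\|\le1/p$.

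For $k\in P$ let $\phi_\pm(k)$ be the average of $f(H,(k\sigma^{\pm1}k')H)$ over $k'\in P$. By (\ref{rel}), $\phi_+$ is right $P_2$-invariant and $\phi_-$ is right $P_1$-invariant. Apply Lemma \ref{triangle} to $k_0H$, $(\sigma k_1)H$, $(\sigma^2k_2)H$ and average over $k_0,k_1,k_2\in P$. In each term move the first argument to $H$ by a unitary congruence, and use (\ref{rankhom}) and (\ref{robust}) in the other arguments. The errors are $o(1)$ uniformly in $H$, and we obtain
\[
\tfrac1{100}\mathcal N(H)\le\frac1{|P|}\sum_{k\in P}\tr\phi_+(k)\phi_-(k)+o(1).
\]
Let $\bar\phi_\pm$ be the mean of $\phi_\pm$. The mean of $\|\phi_\pm\|_2^2$ is at most $\mathcal N(H)+o(1)$. So by (\ref{angle}) the right-hand side is at most $\tr\bar\phi_+\bar\phi_-+p^{-1/2}\mathcal N(H)+o(1)$. It remains to note that $p^{-1/2}<1/200$ and
\[
\tr\bar\phi_+\bar\phi_-\le\|\tfrac12(\bar\phi_++\bar\phi_-)\|_2^2=\|\Phi(H)\|_2^2+o(1).\qedhere
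\]
\end{proof}

\begin{theorem}\label{rank}
There is $\eta_0\in(0,1)$ such that the following holds for all large primes $m$. If $n_m\le n\le(1+\eta_0)n_m$ and $U:S\to U(n)$ satisfies $\|U(s)-E_m(s)\oplus1\|_2\le\eta_0$ for all $s\in S$, then $\prk r(U)\ge\eta_0$ for some $r\in\mathcal R$.
\end{theorem}

\begin{proof}
Suppose not. Then along a sequence $m\to\infty$ there are maps $U$ with $n/n_m\to1$, $\|U(s)-E_m(s)\oplus1\|_2\to0$ and $\prk r(U)\to0$ for all $r\in\mathcal R$. Replacing $U(s)$ by a unitary polar factor of its $n_m\times n_m$ corner is a change of rank $o(n)$. So we may assume $n=n_m$. We write $E=E_m$, and $x\approx y$ if $\rk(x-y)\to0$.

\medskip
\textbf{STEP 1}: Removing the scalars from the relations of $K$.

For each $r\in\mathcal R$ we have $r(U)\approx\zeta_r$ with $|\zeta_r|=1$. Since $\|r(U)-1\|_2\to0$, we have $\zeta_r\to1$. In particular $U(g)U(h)\approx e^{i\theta(g,h)}U(gh)$ on $P$, with $\theta\to0$. By associativity, $\theta$ is a real 2-cocycle for large $m$. Thus $\theta(g,h)=\alpha(g)+\alpha(h)-\alpha(gh)$, where $\alpha(g)$ is the mean of $\theta(g,\cdot)$. Multiplying the generators by scalars tending to $1$, we may therefore assume that $\theta=0$ and $U(\sigma)^3\approx1$. The scalars in the other relations (\ref{rel}) are then $p$-th roots of unity, so they are eventually equal to $1$.

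Extend $U$ to $K$ by fixing a word for each element. Then $\rho=E\oplus U$ satisfies (\ref{rankhom}), and $U(z)\approx\zeta$ for some scalars $\zeta=\zeta_m$ of modulus one.

\medskip
\textbf{STEP 2}: A minimization problem.

Let $\kappa\in(0,1/8)$ be a small constant. Below $m$ is large in terms of $\kappa$, and the constants in $O(\cdot)$ depend on neither $\kappa$ nor $m$. Put $T=10^8m$. For positive definite $H\in M_{2n}(\mathbb C)$ and $t\in[1,T]$ let $C=\frac12(H+H^{-1})$ and
\begin{align*}
\mathcal E(H)&=\mathbb E\tr\log\tfrac12(H+sH)-\tr\log H,\\
\Psi(H,t)&=\mathcal E(H)+\kappa\tr\log(1+tC^{-1})+\kappa^2\tr\log C-\tfrac\kappa4\log t .
\end{align*}
By concavity of $\log\det$ we have $\mathcal E\ge0$. Let $J=1\oplus(-1)$, and let $\mathcal X$ be the set of $H$ with $JH^{-1}J=H$. These are the matrices
\[
H=\exp\begin{pmatrix}0&b^*\\b&0\end{pmatrix},\qquad b\in M_n(\mathbb C),
\]
and for them $C=\cosh|b|\oplus\cosh|b^*|$. Because of the term $\kappa^2\tr\log C$, the function $\Psi$ attains its minimum on $\mathcal X\times[1,T]$. From now on $(H,t)$ is a point of minimum. Put
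\[
q=t(t+C)^{-1}=q_1\oplus q_2 .
\]
Then $0\le q\le1$, and $q_1,q_2$ are unitarily equivalent.

Let $H_0\in\mathcal X$ correspond to the positive scalar $b$ with $\cosh b=10^8$. It commutes with $E\oplus E$, so $\mathcal E(H_0)\to0$. Hence
\[
-\tfrac\kappa4\log t\le\Psi(H_0,10^8)\le\kappa\log2-\tfrac\kappa8\log10^8+o(1),
\]
which gives $t\ge100$. Since $t\,\partial\Psi/\partial t=\kappa(\tr q-\frac14)$, we conclude that
\begin{equation}\label{quarter}
\tr q\le\tfrac14,\quad\text{with equality if }t<T.
\end{equation}

The matrix $J$ commutes with $\rho$, and $\det(A^{-1}+B^{-1})=\det(A+B)/\det(AB)$. So $\Psi(\cdot,t)$ is invariant under the involution $H\mapsto JH^{-1}J$, which is linear in the coordinate $\log H$. Therefore $H$ is a critical point of $\Psi(\cdot,t)$ on the set of {\it all} positive definite matrices. The derivative of $\mathcal E$ in the direction $H^{1/2}ZH^{1/2}$ is $2\tr Z\Phi(H)$, and that of $\tr\psi(\log H)$ is $\tr Z\psi'(\log H)$. Thus
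\begin{equation}\label{critical}
2\Phi(H)=(\kappa q-\kappa^2)\tanh(\log H).
\end{equation}
Hence $\|\Phi(H)\|_2\le\kappa/2$, and $\mathcal N(H)=O(\kappa^2)$ by Lemma \ref{garland}. The finite set $P\sigma P$ generates $K$. So the first inequality of Lemma \ref{triangle}, together with (\ref{robust}), gives
\begin{equation}\label{move}
d(H,gH)=O(\kappa)\qquad(g\in S\cup\{z\}).
\end{equation}

\medskip
\textbf{STEP 3}: The case $t<T$ is impossible.

Multiply (\ref{critical}) by $f(H,1)=\frac12\tanh(\frac12\log H)$ and take the trace. Using Lemma \ref{lip}(2) we get
\[
\tfrac12\tr(\kappa q-\kappa^2)(1-C^{-1})=\mathbb E\big(\beta(H;sH,1)+\beta(sH;H,1)\big)\le c\,\mathcal N(H).
\]
So $\tr q(1-C^{-1})=O(\kappa)$. Since $1-q\le2(1-C^{-1})+2/t$, this implies
\begin{equation}\label{proj}
\tr(q-q^2)\le\tfrac1{50}+O(\kappa).
\end{equation}
On the other hand, if $t=\cosh y$ with $y>0$, then
\[
q=\coth y\,\big(f(H,e^{-y})-f(H,e^{y})\big).
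\]
By Lemma \ref{lip}(1) and (\ref{move}), $\|\rho(s)q\rho(s)^*-q\|_2=O(\kappa)$ for $s\in S$. By (\ref{gap}), $\|q_1-q_1^0\|_2=O(\kappa)$. Here $q_1^0=\alpha_1\oplus\alpha_2$, with scalars $\alpha_i\ge0$ on two blocks of equal size, and $\alpha_1+\alpha_2=1/2$ by (\ref{quarter}). Hence $\tr q^2\le\frac18+O(\kappa^2)$, while $\tr q=\frac14$. For small $\kappa$ this contradicts (\ref{proj}).

\medskip
\textbf{STEP 4}: The case $t=T$ is impossible.

By (\ref{quarter}), the spectral subspace of $\cosh|b|$ for $[T/5,\infty)$ has dimension at least $0.7n$. One of the two eigenvalues $\lambda=e^{\pm2\pi i/m}$ of $E(z)$ satisfies $|\lambda-\zeta|\ge\sin(2\pi/m)\ge2/m$. Its eigenspace meets this spectral subspace in a subspace $W$ of dimension at least $0.2n$.

Write $b=V|b|$ with $V$ unitary, and for $\xi\in W$ put $\xi_\pm=(\xi,\pm V\xi)$. The vectors $\xi_+$ and $\xi_-$ lie in the spectral subspaces of $H$ for $[T/5,\infty)$ and $(0,5/T]$ respectively. For $w=E(z)\oplus\zeta$ we have
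\[
w^*\xi_-=\tfrac12(\bar\lambda-\bar\zeta)\xi_++\tfrac12(\bar\lambda+\bar\zeta)\xi_- .
\]
Therefore
\[
\langle wHw^*\xi_-,\xi_-\rangle\ge\frac T{5m^2}\|\xi_-\|^2\ge3\langle H\xi_-,\xi_-\rangle .
\]
By the minimax principle, the matrix $\Delta$ in (\ref{Delta}) for the pair $H,wHw^*$ has at least $0.2n$ eigenvalues not exceeding $-1/2$. So $d(H,wHw^*)^2\ge1/160$. Since $w\approx\rho(z)$, for small $\kappa$ this contradicts (\ref{move}) and (\ref{robust}).
\end{proof}

\section{A criterion for instability}

\begin{lemma}\label{cover}
Let $V\subset\mathbb R^N$ be the zero set of polynomials of degree at most $D$, let $V_0\subset V$ lie in the ball of radius $\sqrt N$ about $0$, and let $0<\epsilon<1$. Suppose that all points of $V$ within distance $\epsilon\sqrt N$ of a point of $V_0$ belong to a semialgebraic set $Z$ with $\dim Z\le d$. Then $V_0$ can be covered by $c^N\epsilon^{-d}$ sets of diameter at most $\epsilon\sqrt N$, where $c$ depends only on $D$.
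\end{lemma}

\begin{proof}
Divide $\mathbb R^N$ into closed cubes of side $\epsilon$, and call the affine span of a face a flat. The projection of $Z$ to any set of more than $d$ coordinates has measure zero. So after a translation of the grid, $Z$ meets no flat of codimension greater than $d$.

For each cube meeting $V_0$ choose a face of minimal dimension which meets $V$. Its codimension $j$ is at most $d$. By minimality, its relative interior contains a connected component of the intersection of $V$ with its flat. By the Milnor--Thom theorem \cite{Mi}, this intersection has at most $D(2D-1)^{N-1}$ components. A face belongs to at most $2^N$ cubes. Finally, the flat is determined by a set of $j$ coordinates, for which there are at most $2^N$ choices in all, and by a grid point of norm at most $2\sqrt N$ in $\mathbb R^j$. The number of such points is at most $\epsilon^{-j}$ times the volume of a $j$-dimensional ball of radius $3\sqrt N$. Comparison with $\int e^{-|x|^2}dx$ bounds this volume by $3^je^N\pi^{j/2}$.
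\end{proof}

From now on $\eta_0$ is the constant of Theorem \ref{rank}.

\begin{theorem}\label{criterion}
Let $G$ be a finitely presented group. Suppose that a homomorphism $G\to Q\ast F_h$ sends elements $a=(a_s)_{s\in S}$ and $x_1,\dots,x_h$ of $G$ to the generators $S$ of $Q$ and to a basis of $F_h$. Put
\[
Z_n=\{\pi\in\Hom(G,U(n))\mid\prk\pi(r(a))\ge\eta_0\text{ for some }r\in\mathcal R\}.
\]
If $\dim Z_n\le(h-1)n^2$ for all large $n$, then $G$ is not flexibly stable.
\end{theorem}

\begin{proof}
Take a finite presentation of $G$ with $g$ generators, among them all $a_s$ and $x_j$. For each of the other generators fix a word representing its image in $Q\ast F_h$. Given $X\in U(n_m)^h$, evaluate these words at $(E_m,X)$. We get a $\delta_m$-almost homomorphism $\varphi_X$ of $G$ with $\varphi_X(a_s)=E_m(s)$ and $\varphi_X(x_j)=X_j$. The image of each relator of $G$ is a fixed product of conjugates of elements of $\mathcal R^{\pm1}$, so $\delta_m\to0$ independently of $X$.

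Suppose that $G$ is flexibly stable, and let $0<\epsilon\le\eta_0/(1+\sqrt{2g})$. For large $m$, each $\varphi_X$ is $\epsilon$-close to a representation $\pi_X$ of some dimension $n\in[n_m,(1+\epsilon)n_m]$. Fix $n$. Identify $M_n(\mathbb C)^g$ with $\mathbb R^N$, $N=2gn^2$, so that the Euclidean norm of $(y_i)$ is $n(\sum\|y_i\|_2^2)^{1/2}$. Then $V=\Hom(G,U(n))$ lies in the ball of radius $\sqrt N$ and is given by equations of degree bounded independently of $n$. By Theorem \ref{rank}, every point of $V$ within distance $\epsilon\sqrt N$ of some $\pi_X$ belongs to $Z_n$.

Apply Lemma \ref{cover} for each $n$ and look only at the generators $x_j$. We find that $U(n_m)^h$ can be covered by at most
\[
c_1^{n_m^2}\,\epsilon^{-(h-1)(1+\epsilon)^2n_m^2}
\]
sets whose $\|\cdot\|_2$-diameter in each coordinate is at most $c_2\epsilon$. Here and below the $c_i$ do not depend on $\epsilon$ and $m$. By \cite{Sz}, a $\|\cdot\|_2$-ball of radius $\epsilon$ in $U(n)$ has Haar measure at most $(c_3\epsilon)^{n^2}$. Hence
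\[
1\le c_1(c_2c_3\epsilon)^h\,\epsilon^{-(h-1)(1+\epsilon)^2},
\]
which is false for small $\epsilon$.
\end{proof}

In the next two sections $k=|S|$, $\nu$ is an integer with
\begin{equation}\label{nu}
\nu\eta_0\ge2k+6,
\end{equation}
and $r_1,\dots,r_l$ is a list in which every element of $\mathcal R$ occurs $\nu$ times. We regard the $r_i$ as non-empty reduced words.

\section{Limit groups}

Recall that a {\it limit group} is a finitely generated fully residually free group. Finitely generated subgroups of iterated extensions of centralizers of free groups are limit groups (see \cite{CG}).

\begin{theorem}\label{limit}
There is a word-hyperbolic limit group which is not flexibly stable. It can be taken to be a double of a free group along finitely many cyclic subgroups.
\end{theorem}

\begin{proof}
Let $F$ be the free group on $S\cup\{y_1,y_2\}$, let $h=2l$, and put
\[
w_0=y_1,\qquad w_{2i-1}=y_1y_2^i,\qquad w_{2i}=r_iy_1y_2^i\qquad(1\le i\le l).
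\]
These elements are primitive. Comparing exponent sums and cyclic lengths, we see that none of them is conjugate to another one or to its inverse. So the subgroups $\langle w_j\rangle$ form a malnormal family. Let $F'$ be a copy of $F$ and let
\[
G=\langle F,F',x_1,\dots,x_h\mid w_0=w_0',\ x_jw_jx_j^{-1}=w_j'\ (1\le j\le h)\rangle .
\]
By malnormality this splitting is acylindrical, so $G$ is hyperbolic (\cite{BF}). For the same reason $\langle F,t_0,\dots,t_h\mid[t_j,w_j]=1\rangle$ is an iterated extension of centralizers. The graph of groups of $G$ is a subgraph of the double cover, given by $t_j\mapsto1\in\mathbb Z/2$, of the graph of groups of this extension. Hence $G$ embeds in it and is a limit group.

Mapping both $F$ and $F'$ onto $Q$, with $y_1,y_2\mapsto1$, we get a homomorphism $G\to Q\ast F_h$. Take $a_s=s\in F$, and let $\pi\in Z_n$. Since
\[
\prk\pi(w_{2i-1})+\prk\pi(w_{2i})\ge\prk\pi(r_i),
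\]
we have $\sum_{j\ge1}\prk\pi(w_j)\ge\nu\eta_0$. Once $\pi$ is fixed on $F$ and $F'$, the unitary $\pi(x_j)$ ranges in a coset of the centralizer of $\pi(w_j)$. By (\ref{cent}) and (\ref{nu}),
\[
\dim Z_n\le\big(2(k+2)+h-\nu\eta_0\big)n^2\le(h-1)n^2 .
\]
Theorem \ref{criterion} completes the proof.
\end{proof}

\section{Hyperbolic 3-manifolds}

In a 3-manifold one cannot amalgamate along arbitrary words, so we will impose the relators by Dehn filling. Long chains of genus two surfaces will force the meridians to be scalar up to small rank. After that each filling relation will lower the dimension, much as in Section 4.

\subsection{An equation in $U(n)$.}

\begin{lemma}\label{equation}
Let $0<\eta\le1$, $e\in\{2,3\}$, and let $n$ be large in terms of $\eta$. Suppose $v,c_1,\dots,c_{2e}\in U(n)$ and $\prk c_i\ge\eta$ for all $i$. Then the set of $x\in U(n)$ with
\[
c_1\,xc_2x^{-1}\cdots c_{2e-1}\,xc_{2e}x^{-1}=v
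\]
has dimension at most $(1-\eta^2/30)n^2$.
\end{lemma}

\begin{proof}
Since $U(n)$ is a real form of $GL_n(\mathbb C)$, it suffices to bound the complex dimension of the variety $V$ of solutions in $GL_n(\mathbb C)$. In this proof all dimensions are complex, and we assume $V\ne\varnothing$.

For an injective linear map $\phi$ defined on a $t$-dimensional subspace $D\subset\mathbb C^n$, let $V_\phi$ be the set of $x\in V$ extending $\phi$. If $V_\phi\neq\varnothing$, put
\[
\operatorname{def}\phi=n(n-t)-\dim V_\phi\ge0 .
\]
A {\it query} asks either for $x\xi$, where $\xi\notin D$, or for $x^{-1}\xi$, where $\xi\notin\phi(D)$. Fix an irreducible component of $V_\phi$ of maximal dimension, and let $j$ be the dimension of the set of answers given by its points. Each of these answers extends $\phi$ to a map $\phi'$ on a subspace of dimension $t+1$. By the fiber dimension theorem,
\[
\operatorname{def}\phi'\le\operatorname{def}\phi-(n-j).
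\]
Call the query {\it expensive} if $j\le(1-\eta)n+t+1$.

We claim that from any $\phi$ with $t<n$ we can reach an expensive query in at most six queries. Take $\xi\notin\phi(D)$ and evaluate the left-hand side of the equation on $\xi$, from right to left. If an answer $\psi$ is followed by the coefficient $c_i$, then the next step is again a query unless $c_i\psi\in D'+\mathbb C\psi$. Here $D'$ is the domain or the range of the partial map before the answer. For each $\zeta\in\mathbb C$ the space $\{\psi\mid(c_i-\zeta)\psi\in D'\}$ has dimension at most $(1-\eta)n+t$. So the exceptional answers lie in a set of dimension at most $(1-\eta)n+t+1$. If the query is not expensive, we can avoid them and continue. If we reach the last query, its only possible answer is $c_1^{-1}v\xi$, so it is expensive. This proves the claim.

Start with $t=0$ and apply the claim $\lfloor\eta n/12\rfloor$ times. At every query $t+1\le\eta n/2$, so each expensive one lowers $\operatorname{def}$ by at least $\eta n/2$. Hence $n^2-\dim V\ge\lfloor\eta n/12\rfloor\,\eta n/2\ge\eta^2n^2/30$.
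\end{proof}

\begin{corollary}\label{loss}
For $0<\eta\le1$ there is $\gamma>0$ such that the following holds for large $n$. If $c_1,\dots,c_6\in U(n)$, $\prk c_i\ge\eta$ for $i\le4$, and $\prk c_5=\prk c_6$, then the set of $x\in U(n)$ with
\begin{equation}\label{six}
c_1\,xc_2x^{-1}\,c_3\,xc_4x^{-1}\,c_5\,xc_6x^{-1}=1
\end{equation}
has dimension at most $(1-\gamma)n^2$.
\end{corollary}

\begin{proof}
Let $\eta'=\eta^2/1000$. If $\prk c_5\ge\eta'$, use Lemma \ref{equation} with $e=3$ and $\eta'$. Otherwise the map $x\mapsto c_1xc_2x^{-1}c_3xc_4x^{-1}$ sends the solutions into $\{v\mid\prk v\le2\eta'\}$. By (\ref{small}) this set has dimension at most $4\eta'n^2+1$, and the fibers have dimension at most $(1-\eta^2/30)n^2$.
\end{proof}

\subsection{Construction of the manifolds.}
By a {\it piece} we mean a compact connected oriented 3-manifold whose boundary is divided into pairs of pants and annuli, called {\it tubes}, such that the complement of the tubes carries a complete hyperbolic metric of finite volume with totally geodesic boundary. Every homeomorphism of thrice-punctured spheres is isotopic to an isometry. So if the pants of several pieces are glued in pairs by orientation-reversing homeomorphisms, the tubes join into tori, and the interior of the resulting manifold is hyperbolic of finite volume (cf.\ \cite{Ad}).

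\medskip
{\it Blocks.} Take vertices $v_i$, $i\in\mathbb Z/6$, and two edges $e_i,e_i'$ from $v_i$ to $v_{i+1}$. Attach four hexagons:
\begin{align*}
D_{00}&=e_1e_2e_3e_4e_5e_6,&D_{10}&=e_1'e_2e_3'e_4e_5'e_6,\\
D_{01}&=e_1e_2'e_3e_4'e_5e_6',&D_{11}&=e_1'e_2'e_3'e_4'e_5'e_6'.
\end{align*}
The result is a closed orientable surface $\Sigma$ of genus two. Let $c_i$ be the loop $e_i'e_i^{-1}$. Collapsing $D_{00}$ we see that
\begin{equation}\label{surface}
\pi_1\Sigma=\langle c_1,\dots,c_6\mid c_1c_3c_5=c_2c_4c_6=c_1c_2c_3c_4c_5c_6=1\rangle .
\end{equation}
A {\it block} is $\Sigma\times[0,1]$, with tubes number $1,3,5$ around $c_1,c_3,c_5$ in $\Sigma\times\{1\}$ and tubes number $2,4,6$ around $c_2,c_4,c_6$ in $\Sigma\times\{0\}$. It has two upper and two lower pants. We call the upper pants in $D_{00}\cup D_{10}$ and the lower pants in $D_{00}\cup D_{01}$ {\it incoming}, and the other two {\it outgoing}. The incoming pants have groups $\langle c_1,c_3,c_5\rangle$ and $\langle c_2,c_4,c_6\rangle$, which together generate $\pi_1\Sigma$.

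A block is a piece. Indeed, collapsing the odd upper edges and the even lower edges of a prism $D_{ij}\times[0,1]$ gives an octahedron. Realize the four octahedra as regular ideal ones, whose dihedral angles are $\pi/2$. The block is obtained from one of them by doubling along the odd side faces and then along the even ones. Four octahedra meet along each vertical edge, and two along each boundary edge.

A {\it chain} of length $b$ consists of blocks $B_1,\dots,B_b$. The outgoing upper (lower) pants of $B_j$ are glued to the incoming upper (lower) pants of $B_{j+1}$, respecting the numbers of the tubes. A chain has four free pants and six long tubes. We denote the ends of tube number $j$ by $j^-$ (in $B_1$) and $j^+$ (in $B_b$). We take $l$ chains, one for each of $r_1,\dots,r_l$. Their length $b$ will be chosen later.

\medskip
{\it The central piece.} Let $Y$ be the connected sum of $k$ copies of $S^1\times S^2$ with $4l$ open balls removed, one for each free pair of pants. Identify $\pi_1Y$ with the free group $F(S)$. Join each boundary sphere to the base point, so that an arc with ends on $\partial Y$ determines an element of $F(S)$. On each sphere mark three points, labelled by the corresponding ends of tubes. For the $i$-th chain draw arcs
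\[
1^+\to3^+,\qquad3^-\to2^-,\qquad2^+\to4^+,\qquad4^-\to1^-,\qquad5^+\to6^-,
\]
and an arc from its point $6^+$ to the point $5^-$ of the next chain, in cyclic order. Let the arc $4^-\to1^-$ represent $r_i$, and let all the other arcs represent $1$.

Myers \cite{My} proved that a non-empty proper 1-manifold in a compact connected orientable 3-manifold, which meets every boundary sphere in at least two points, is homotopic relative to its boundary to one whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. Apply this to our arcs. Let $X_0$ be the exterior, with the annuli around the arcs as tubes. By Thurston's hyperbolization theorem for pared manifolds (\cite{Mo}), $X_0$ has a geometrically finite hyperbolic structure in which the tubes are the cusps. The boundary of its convex core consists of thrice-punctured spheres and is therefore totally geodesic. So $X_0$ is a piece. It does not depend on $b$.

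\medskip
{\it Gluing and filling.} Glue the chains to $X_0$ according to the labels. We get a hyperbolic manifold $X$ with boundary tori $T_0,\dots,T_l$. For $i\ge1$ the torus $T_i$ contains tubes $1,2,3,4$ of the $i$-th chain, while $T_0$ contains tubes $5,6$ of all the chains. A {\it meridian} is an element conjugate to the core of a tube or to its inverse. A {\it longitude} is a simple closed curve on some $T_i$ which runs once along each of its tubes. Each torus has infinitely many isotopy classes of longitudes. By Thurston's Dehn filling theorem \cite{Th}, all fillings which avoid a finite set of slopes on each torus are hyperbolic. So we can choose longitudes $\lambda_i\subset T_i$ such that filling along them gives a closed orientable hyperbolic 3-manifold $M$.

\subsection{The fundamental group.}

\begin{lemma}\label{group}
There are elements $a=(a_s)_{s\in S}$ and a finite set of meridians $\mathcal M$ in $\pi_1X_0$, independent of $b$ and of the longitudes, with the following properties.
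\begin{enumerate}
\item $\pi_1M$ is generated by $a$, $\mathcal M$ and elements $x_{i,j}$, $1\le i\le l$, $1\le j\le b+2$.
\item For $j\le b$ the element $x_{i,j}$ satisfies an equation (\ref{six}) whose coefficients are words in $\mathcal M$ and $x_{i,1},\dots,x_{i,j-1}$. The first four coefficients are meridians of $T_i$, and the last two are meridians of $T_0$.
\item In $\pi_1M$ we have $r_i(a)=w_i(\mathcal M,x_{i,1},\dots,x_{i,b+2})$ for some word $w_i$.
\item For $h=l(b+2)-1$ there is a homomorphism $\pi_1M\to Q\ast F_h$ which sends $a_s$ to $s$ and sends $h$ of the elements $x_{i,j}$ to a basis of $F_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_1X_0\to\pi_1Y=F(S)$ is onto, and its kernel is generated by meridians. Let $a_s$ be a preimage of $s$. Join each pair of pants of $X_0$ to the base point, compatibly with the paths chosen in $Y$. In each tube of $X_0$ fix an arc running along it, and close this arc up through the pants and these paths. The resulting element of $\pi_1X_0$ is a product of meridians, multiplied on the left by $r_i(a)$ in the case of the $i$-th arc $4^-\to1^-$. Choose a finite set $\mathcal M$ of meridians which contains those used here, contains generators of the groups of the pants, and together with $a$ generates $\pi_1X_0$.

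The group $\pi_1X$ is the fundamental group of a graph of groups whose vertices are the pieces and whose edges are the pants. In each chain put $B_0=X_0$. As a maximal tree take the upper pants between $B_{j-1}$ and $B_j$, $1\le j\le b$, in all the chains. In the $i$-th chain let $x_{i,j}$ be the stable letter of the lower pants between $B_{j-1}$ and $B_j$. Let $x_{i,b+1},x_{i,b+2}$ be the stable letters of the two pants between $B_b$ and $X_0$.

The generators $c_1,c_3,c_5$ of $\pi_1B_j$ are meridians lying in $\pi_1B_{j-1}$, and $c_2,c_4,c_6$ are conjugates of such meridians by $x_{i,j}$. For $j=1$ these meridians lie in $\langle\mathcal M\rangle$. By induction, $\pi_1B_j\subset\langle\mathcal M,x_{i,1},\dots,x_{i,j}\rangle$. This proves (1), and the last relation in (\ref{surface}) gives (2).

After an isotopy we may assume that the longitudes run through $X_0$ along the fixed arcs. For $i\ge1$ the longitude $\lambda_i$ meets only $X_0$ and the $i$-th chain. So it is conjugate to $r_i(a)$ times a word in $\mathcal M$ and $x_{i,1},\dots,x_{i,b+2}$. This proves (3).

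Define $\theta:\pi_1X\to F(S)\ast F_{h+1}$ to be the natural map on $\pi_1X_0$, to be trivial on the blocks, and to send the stable letters to a basis of $F_{h+1}$. It is well defined because the edge groups are generated by meridians. For $i\ge1$ the longitude $\lambda_i$ goes out and back along the upper edges of the $i$-th chain, then out and back along the lower edges, and then along the arc $4^-\to1^-$. Hence $\theta(\lambda_i)$ is conjugate to $r_i$. The longitude $\lambda_0$ crosses each edge of the graph exactly once. So $\theta(\lambda_0)$ is a word in which each basis element of $F_{h+1}$ occurs exactly once, and killing it eliminates one of them. This proves (4).
\end{proof}

\begin{theorem}\label{main}
There are infinitely many closed orientable hyperbolic 3-manifolds whose fundamental groups are not flexibly stable. In particular these groups are not matricially stable.
\end{theorem}

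\begin{proof}
Put $\eta=\eta_0/(4|\mathcal M|)$, and let $\gamma$ be given by Corollary \ref{loss} for $\eta/2$. Take any $b$ with
\[
b\gamma\ge k+|\mathcal M|+2 .
\]
This is possible because $\mathcal M$ does not depend on $b$. The first Betti number of $M$ is at least $h=l(b+2)-1$, so we get infinitely many manifolds. By Lemma \ref{group}(4) and Theorem \ref{criterion}, it suffices to show that $\dim Z_n\le(h-1)n^2$ for $G=\pi_1M$ and large $n$. We divide $Z_n$ into two parts.

First consider those $\pi$ for which $\prk\pi(\mu)>\eta$ for some $\mu\in\mathcal M$. The function $\prk\pi(\cdot)$ is constant on the meridians of each torus. By the relation $c_1c_3c_5=1$, a meridian of $T_0$ is a product of two meridians of $T_1$. So there is $i\ge1$ such that this function is at least $\eta/2$ on the meridians of $T_i$. Choose the values of $\pi$ on $a$ and $\mathcal M$, and then successively on $x_{i,1},\dots,x_{i,b}$. By Lemma \ref{group}(2) and Corollary \ref{loss}, each of these $b$ unitaries ranges in a set of dimension at most $(1-\gamma)n^2$. There are $h+1$ stable letters in all. So this part of $Z_n$ has dimension at most
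\[
(k+|\mathcal M|+h+1-b\gamma)n^2\le(h-1)n^2 .
\]

Now consider those $\pi\in Z_n$ for which $\prk\pi(\mu)\le\eta$ for all $\mu\in\mathcal M$. By (\ref{small}), the values of $\pi$ on $a$ and $\mathcal M$ range in a set of dimension at most
\[
kn^2+|\mathcal M|(2\eta n^2+1)\le(k+1)n^2 .
\]
Fix these values. There is a subspace $W\subset\mathbb C^n$ of codimension at most $\eta_0n/4$ on which every $\pi(\mu)$, $\mu\in\mathcal M$, is scalar. The group $U(W)$, acting trivially on $W^\perp$, commutes with $\pi(\mathcal M)$ and has dimension at least $(1-\eta_0/2)n^2$.

Since $\pi\in Z_n$, there are at least $\nu$ indices $i$ with $\prk\pi(r_i(a))\ge\eta_0$. For such an $i$, by (\ref{cent}), the orbit of $\pi(r_i(a))$ under conjugation by $U(W)$ has dimension at least $\eta_0n^2/2$. The map
\[
U(n)^{b+2}\to U(n),\qquad x\mapsto w_i(\pi(\mathcal M),x),
\]
commutes with conjugation by $U(W)$. Its fibers over the points of this orbit are thus all isomorphic, and so have dimension at most $(b+2-\eta_0/2)n^2$. By Lemma \ref{group}(3), the tuple $(\pi(x_{i,j}))_j$ lies in the fiber over $\pi(r_i(a))$. Different chains involve different stable letters. Therefore, by (\ref{nu}), this part of $Z_n$ has dimension at most
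\[
(k+1+h+1-\nu\eta_0/2)n^2\le(h-1)n^2 .\qedhere
\]
\end{proof}

\noindent{\bf Remark.} The relation $\lambda_0=1$ was not used in the dimension count. So leaving $T_0$ unfilled gives one-cusped hyperbolic 3-manifolds of finite volume whose groups are not flexibly stable. By \cite{FW}, all the groups in Theorems \ref{limit} and \ref{main} are very flexibly stable, and their full $C^*$-algebras are RFD and have the lifting property.

\medskip
Our manifolds are built for the purpose, and the dimension count is specific to matrices. It leaves the following open.

\medskip
\textbf{Question}: Is the fundamental group of some hyperbolic 3-manifold of finite volume matricially stable? Are the groups in Theorems \ref{limit} and \ref{main} $II_1$-factor stable in the sense of \cite{HS}?

\end{document}
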